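\documentclass{amsart}
\usepackage{amssymb,amsmath,enumerate,hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{question}[theo]{Question}

\def\Z{{\mathbb Z}}
\def\F{{\mathbb F}}
\def\cA{{\mathcal A}}
\def\cC{{\mathcal C}}
\def\cL{{\mathcal L}}
\def\Aut{{\rm Aut}}
\def\id{{\rm id}}
\def\e{\varepsilon}

\begin{document}
\title[Automorphism groups of subquadratic and zero entropy subshifts]{On automorphism groups of subshifts of subquadratic complexity and of zero entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $(X,\sigma)$ be a subshift whose word complexity satisfies $\liminf p_X(n)/n^2=0$. We prove that every finitely generated group of automorphisms of $(X,\sigma)$ is virtually abelian. If the subshift is transitive, then $\Aut(X,\sigma)/\langle\sigma\rangle$ is locally finite, and its order is at most $\liminf p_X(n)/n$ when $X$ is infinite. The quadratic threshold and the bound on the order are both optimal. The proofs rest on a finite graph that records which cylinders are mapped exactly onto cylinders. With the same graph we show that every minimal subshift of zero entropy has an amenable automorphism group, as conjectured by Cyr and Kra, and that no infinite group with property (T) acts faithfully by automorphisms on a subshift of zero entropy.
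\end{abstract}

\maketitle

\section{Introduction}

The automorphisms of a subshift $(X,\sigma)$ are the homeomorphisms of $X$ that commute with the shift map $\sigma$. They form a countable group $\Aut(X,\sigma)$, in which the subgroup $\langle\sigma\rangle$ is central. For a nontrivial mixing shift of finite type this group contains all finite groups and nonabelian free groups \cite{Hed,BLR}. It is much smaller when the number $p_X(n)$ of words of length $n$ grows slowly, and one would like to know at which growth rates each restriction stops.

S. Donoso, F. Durand, A. Maass and S. Petite \cite[Theorem 3.1]{DDMP} proved that $\Aut(X,\sigma)/\langle\sigma\rangle$ is finite when $\liminf p_X(n)/n<\infty$, provided that some point with dense $\omega$-limit set is asymptotic to a different point. This covers the minimal case, which was obtained independently by V. Cyr and B. Kra \cite{CKlin}; see also \cite{CQY}. Under the stronger assumption $p_X(n)=O(n)$, it is shown in \cite{CKlin} that the quotient is finite for every transitive subshift and that, without transitivity, finitely generated subgroups of $\Aut(X,\sigma)$ are virtually abelian.

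Between linear and quadratic growth the quotient may be infinite, as V. Salo \cite{Sa} showed. For transitive subshifts with $\liminf p_X(n)/n^2=0$, Cyr and Kra \cite{CKquad} deduced from a theorem of A. Quas and L. Zamboni \cite{QZ} that it is a periodic group. This leaves room for infinite finitely generated periodic groups. R. Pavlov and S. Schmieding \cite{PS} excluded them, by proving that the quotient is locally finite, when $p_X(n)\le n(\log\log n)^{o(1)}$ along a subsequence. Assuming the Gap Conjecture on the growth of groups, they reached $p_X(n)=o(n^{3/2}/\log n)$. For subshifts that need not be transitive, $\Aut(X,\sigma)$ is known to be amenable when $p_X(n)=o(n^2/\log n)$ (\cite{PS}, improving \cite{CKslow}), and to contain no free semigroup on two generators when $\liminf p_X(n)/n^2=0$ \cite{CKslow}.

In Theorem \ref{theo:main} of Section \ref{sec:subquadratic} we treat the whole subquadratic range. If $\liminf p_X(n)/n^2=0$, then every finitely generated subgroup of $\Aut(X,\sigma)$ is virtually abelian, with no assumption on the dynamics. If moreover $(X,\sigma)$ is transitive, then $\Aut(X,\sigma)/\langle\sigma\rangle$ is locally finite, and for infinite $X$ its order is at most $\liminf p_X(n)/n$. In particular the hypothesis on asymptotic points in \cite{DDMP} can be replaced by transitivity alone. Together with a construction from \cite{PS}, the theorem identifies the quotients that occur for transitive subshifts of subquadratic complexity: they are exactly the countable locally finite groups. The examples of Section \ref{sec:examples} show that the first two conclusions fail for complexities below $\e n^2$, however small $\e>0$ is, and that the bound on the order is attained.

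For minimal subshifts, restrictions persist far above quadratic growth. Cyr and Kra \cite{CKstr} proved that $\Aut(X,\sigma)$ is amenable if $X$ is minimal and $\log p_X(n)=o(n^\beta)$ for some $\beta<1/2$. They conjectured that zero entropy is enough. J. Frisch and O. Tamuz \cite{FT} showed that the group is sofic in that case. We prove the conjecture in Theorem \ref{theo:amenable} of Section \ref{sec:entropy}. In Theorem \ref{theo:T} we show that for any subshift of zero entropy, minimal or not, the subgroups of $\Aut(X,\sigma)$ with Kazhdan's property (T) are finite.

All these results come from one construction. Given finitely many automorphisms, we join two words of length $n$ when one of the automorphisms maps the first cylinder exactly onto the second. The number of missing edges is at most a constant times $p_X(n+1)-p_X(n)$. The closed paths at a word $u$ define a group $H_u$ whose elements carry no information across an occurrence of $u$, and the component of $u$ is a piece of the Schreier graph of $H_u$. Zero entropy gives a piece with small boundary. Subquadratic complexity gives, through an isoperimetric inequality, a word for which $\langle\sigma\rangle H_u$ has finite index.

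Several ingredients have clear precedents. That automorphisms act as approximate permutations of the words of a given length is the idea of \cite{FT}. That automorphisms of small radius preserving a word generate a finite group, in a minimal subshift, is a lemma of \cite{CKstr}, which was extended to chains of subshifts in \cite{CKslow}. Proposition \ref{prop:finite} is a version of that lemma with no bound on the radius. The counting of rectangles in Proposition \ref{prop:order} is in the spirit of \cite{QZ} and \cite{CKquad}, although we do not use their results. We end with the questions that our method does not settle.

\section{Preliminaries, notation and background}

\subsection{Subshifts}

Let $\cA$ be a finite alphabet and let $\sigma$ be the shift on $\cA^\Z$, given by $(\sigma x)_i=x_{i+1}$. A \emph{subshift} is a closed set $X\subseteq\cA^\Z$ with $\sigma X=X$. The subshifts in our statements are nonempty, but we allow the empty set as a subshift of a given one. A subshift is \emph{transitive} if some orbit $\{\sigma^ix;\ i\in\Z\}$ is dense, and \emph{minimal} if all orbits are dense. An infinite transitive subshift has no isolated periodic point, since an isolated point belongs to every dense orbit.

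Intervals are intervals of integers, and $x_I$ is the restriction of $x$ to $I$. We write $\cL_n(X)$ for the set of words of length $n$ of $X$, and
$$p_X(n)=\sharp\cL_n(X),\qquad s_X(n)=p_X(n+1)-p_X(n).$$
The subshift has \emph{zero entropy} if $\log p_X(n)=o(n)$. The \emph{cylinder} of $u\in\cL_n(X)$ is $[u]=\{x\in X;\ x_{[0,n)}=u\}$, and $u$ \emph{occurs at $i$} in $x$ if $\sigma^ix\in[u]$. We let $U_u$ be the set of points of $X$ in which $u$ occurs. It is open and $\sigma$-invariant, so $\overline{U_u}$, $X\setminus U_u$ and $\partial U_u=\overline{U_u}\setminus U_u$ are subshifts.

We use the Morse--Hedlund theorem \cite{MH} in the following form: if a twosided sequence has at most $q$ different blocks of some length $N\ge q$, then it is periodic with a period at most $q$.

\begin{lem}\label{lem:complexity}
Let $X\subseteq \cA^\Z$ be a subshift.
\begin{enumerate}
\item $s_Y(n)\le s_X(n)$ for every subshift $Y\subseteq X$.
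\item $s_X(n+1)\le \sharp\cA\cdot s_X(n)$.
\item If $X$ has zero entropy, then $\liminf s_X(n)/p_X(n)=0$.
\item If $\liminf s_X(n)/n=0$, then $\liminf s_X(n)^2/p_X(n)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $d(u)$ be the number of letters $a$ with $ua\in\cL_{n+1}(X)$. Then $s_X(n)=\sum_{u\in\cL_n(X)}(d(u)-1)$, which gives (1). It also gives (2), because $d(au)\le d(u)$ for every letter $a$ with $au\in\cL_{n+1}(X)$. If (3) failed, $p_X$ would grow exponentially.

If (4) failed, there would be $K\ge1$ and $n_0$ with $s_X(n)\ge\sqrt{p_X(n)}/K$ for $n\ge n_0$. Then $p_X(n+1)\ge\big(\sqrt{p_X(n)}+\frac1{3K}\big)^2$ for these $n$. Hence $\sqrt{p_X(n)}\ge (n-n_0)/(3K)$ and $s_X(n)\ge(n-n_0)/(3K^2)$, a contradiction.
\end{proof}

\subsection{Groups of automorphisms}

By the Curtis--Hedlund--Lyndon theorem \cite{Hed}, each $\phi\in\Aut(X,\sigma)$ has a \emph{radius}, that is, an integer $r\ge1$ such that $x_{[-r,r]}$ determines $(\phi x)_0$. Only finitely many automorphisms have a given radius. If a subgroup $G\le\Aut(X,\sigma)$ preserves a subshift $Y$, we write $G|_Y$ for its image in $\Aut(Y,\sigma)$. Observe that if $\phi[u]=[u]$, then $u$ occurs at the same positions in $x$ and in $\phi x$, for every $x\in X$.

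A group is \emph{locally finite} if its finitely generated subgroups are finite, and \emph{virtually abelian} if it has an abelian subgroup of finite index. We use freely that finite index subgroups of finitely generated groups are finitely generated, and that a finitely generated virtually abelian group whose elements have finite order is finite.

In the next two lemmas, $\cC$ is either the class of finite groups or the class of virtually abelian groups. Each is closed under subgroups, quotients and finite products, and contains every group that has a finite index subgroup in the class. We call a finitely generated group $G\le\Aut(X,\sigma)$ \emph{$\cC$-critical} if $G\notin\cC$ but $G|_Y\in\cC$ for every $G$-invariant subshift $Y\subsetneq X$.

\begin{lem}\label{lem:zorn}
If $G\le\Aut(X,\sigma)$ is finitely generated and $G\notin\cC$, then there is a $G$-invariant subshift $Y\subseteq X$ such that $G|_Y$ is a $\cC$-critical subgroup of $\Aut(Y,\sigma)$.
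\end{lem}

\begin{proof}
Let $(Y_\alpha)$ be a chain of $G$-invariant subshifts with intersection $Y$, and suppose that $G|_Y\in\cC$. By Zorn's lemma, it is enough to show that $G|_{Y_\alpha}\in\cC$ for some $\alpha$.

Take a finite index subgroup $G_1\le G$ such that $G_1|_Y$ is trivial (respectively, abelian). Let $E$ be a finite generating set of $G_1$ (respectively, the set of commutators of pairs of elements of such a set). The open set $\{x\in X;\ (gx)_0=x_0\text{ for all }g\in E\}$ contains $Y$, so by compactness it contains some $Y_\alpha$. Since $Y_\alpha$ is $\sigma$-invariant, $E$ acts trivially on it. Thus $G_1|_{Y_\alpha}$ is trivial (respectively, abelian).
\end{proof}

\begin{lem}\label{lem:critical}
Let $G\le\Aut(X,\sigma)$ be $\cC$-critical. Let $U\subseteq X$ be nonempty, open, and invariant under $\sigma$ and under a finite index subgroup $G'\le G$. Then $G'|_{\partial U}\in\cC$ and $G'|_{\overline U}\notin\cC$.
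\end{lem}

\begin{proof}
The set $U$ has finitely many images $V_1,\dots,V_k$ under $G$. The $G$-invariant subshift $\bigcup_i\partial V_i$ is nowhere dense, so it differs from $X$. This gives the first assertion.

The $G$-invariant subshift $Y=X\setminus\bigcup_iV_i$ also differs from $X$, so $G|_Y\in\cC$. Let $N\le G'$ be a normal subgroup of finite index in $G$. It preserves each $V_i$, and $N|_{\overline{V_i}}$ is isomorphic to $N|_{\overline U}$ by conjugation. As $X=Y\cup\bigcup_i\overline{V_i}$, the group $N$ embeds in $N|_Y\times\prod_iN|_{\overline{V_i}}$. If $G'|_{\overline U}$ were in $\cC$, then $N$ and $G$ would be too.
\end{proof}

\section{Automorphism groups of subshifts with subquadratic complexity}\label{sec:subquadratic}

We work under the condition
\begin{equation}\label{eq:hyp}
\liminf_{n\to+\infty}\frac{p_X(n+1)-p_X(n)}{n}=0 .
\end{equation}
It holds whenever $\liminf p_X(n)/n^2=0$, as one sees by summing the differences. By Lemma \ref{lem:complexity}(1) it passes to subshifts of $X$. The main result of this section is the following.

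\begin{theo}\label{theo:main}
Let $(X,\sigma)$ be a subshift such that $\displaystyle\liminf_{n\to+\infty}p_X(n)/n^2=0$ or, more generally, such that \eqref{eq:hyp} holds. Then,
\begin{enumerate}
\item Every finitely generated subgroup of $\Aut(X,\sigma)$ is virtually abelian. In particular, $\Aut(X,\sigma)$ is amenable.
\item If $(X,\sigma)$ is transitive, then $\Aut(X,\sigma)/\langle\sigma\rangle$ is locally finite.
\item If $(X,\sigma)$ is transitive and infinite, then
$$\sharp\big(\Aut(X,\sigma)/\langle\sigma\rangle\big)\le\liminf_{n\to+\infty}\frac{p_X(n)}{n}.$$
\end{enumerate}
\end{theo}

Statement (3) shows that the automorphism group of an infinite transitive subshift with $\liminf p_X(n)/n<\infty$ is virtually $\Z$. This contains the finiteness assertion of \cite[Theorem 3.1]{DDMP}, as well as Theorems 1.3 and 1.4 of \cite{CKlin}.

The conclusion of Statement (2) cannot be strengthened. By \cite[Theorem 1.5]{PS}, for every countable locally finite group $G$ and every unbounded increasing function $f$ there is a minimal subshift with $p_X(n)=o(nf(n))$ and $\Aut(X,\sigma)/\langle\sigma\rangle\cong G$. Taking $f(n)=n$ we obtain a classification.

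\begin{cor}
A group is isomorphic to $\Aut(X,\sigma)/\langle\sigma\rangle$ for some transitive subshift with $\liminf p_X(n)/n^2=0$ if and only if it is countable and locally finite.
\end{cor}

\subsection{The graph of cylinders}\label{sec:graph}

In this subsection and the next, $X$ is an arbitrary subshift. We fix a finite nonempty set $S=S^{-1}\subseteq\Aut(X,\sigma)$, a common radius $r$ of its elements, and we let $G$ be the group generated by $S$.

For $n\ge r$, let $\Gamma_n$ be the graph with vertex set $\cL_n(X)$ that has an edge labelled $\phi\in S$ from $u$ to $v$ whenever
$$\phi[u]=[v].$$
For each label, a vertex has at most one outgoing and one incoming edge. Each edge has a reverse edge, labelled by the inverse automorphism. The \emph{label} of a path whose successive edges are labelled $\phi_1,\dots,\phi_k$ is $\phi_k\cdots\phi_1\in G$. We denote by $H_u$ the set of labels of closed paths at $u$. It is a subgroup of $G$ that preserves $[u]$. It is finitely generated, being an image of the fundamental group of a finite graph.

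A vertex is \emph{singular} if some $\phi\in S$ labels none of its outgoing edges. Let $b_n$ be the number of singular vertices, and $b(C)$ the number of those lying in a connected component $C$.

Let $C$ be the component of $u$. To $v\in C$ we associate the coset $gH_u$, where $g$ is the label of a path from $u$ to $v$. This coset does not depend on the path, and it determines $v$ because $g[u]=[v]$. In this way \emph{we regard $C$ as a finite subset of $G/H_u$}. An edge labelled $\phi$ then goes from $v$ to $\phi v$. In particular,
\begin{equation}\label{eq:boundary}
\sharp(\phi C\setminus C)\le b(C)\qquad\text{for all }\phi\in S.
\end{equation}

\begin{lem}\label{lem:singular}
There is a constant $K$, depending only on $\sharp S$, $r$ and $\sharp\cA$, such that $b_n\le K s_X(n)$ for all $n\ge r$.
\end{lem}

\begin{proof}
Fix $\phi\in S$ and put $\Delta=p_X(n+2r)-p_X(n)$. Consider the bipartite graph on two copies of $\cL_n(X)$ in which $u$ on the left is joined to $v$ on the right if $\phi[u]\cap[v]\ne\emptyset$. It has no isolated vertex. It has at most $p_X(n)+\Delta$ edges, since $x_{[-r,n+r)}$ determines both $x_{[0,n)}$ and $(\phi x)_{[0,n)}$. So on each side the sum of the numbers $\deg-1$ is at most $\Delta$.

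It follows that at most $\Delta$ left vertices have degree at least $2$, and that at most $2\Delta$ left vertices are joined to a right vertex of degree at least $2$. Any other left vertex $u$ is joined to a single $v$, which is joined only to $u$, and this means that $\phi[u]=[v]$. Thus $b_n\le3\Delta\cdot\sharp S$. Finally, $\Delta\le 2r(\sharp\cA)^{2r}s_X(n)$ by Lemma \ref{lem:complexity}(2).
\end{proof}

The radius of an element of $H_u$ may be much larger than $n$. Even so, an occurrence of $u$ acts as a wall for it.

\begin{lem}\label{lem:wall}
Let $u\in\cL_n(X)$ and $h\in H_u$. Every large enough $\rho$ has the following property. Suppose that $x,y\in X$ agree on $[a,c)$, where $c-a\ge n$. If $u$ occurs at $a$ in $x$, then $hx$ and $hy$ agree on $[a,c-\rho)$. If $u$ occurs at $c-n$ in $x$, then $hx$ and $hy$ agree on $[a+\rho,c)$.
\end{lem}

\begin{proof}
Write $h=\phi_k\cdots\phi_1$ as the label of a closed path $u=u_0,u_1,\dots,u_k=u$, and let $\rho\ge kr$. Suppose that $u$ occurs at $a$ in $x$, hence also in $y$. Then $u_j$ occurs at $a$ in both $\phi_j\cdots\phi_1x$ and $\phi_j\cdots\phi_1y$. We claim that these two points agree on $[a,c-jr)$. If this holds for $j$, then their images under $\phi_{j+1}$ agree on $[a+r,c-(j+1)r)$. The images also agree on $[a,a+n)$, where both read $u_{j+1}$. As $n\ge r$, the claim follows by induction. The second assertion is symmetric.
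\end{proof}

\begin{prop}\label{prop:finite}
Let $u\in\cL_n(X)$, let $H$ be a finitely generated subgroup of $H_u$, and let $Y\subseteq X$ be an $H$-invariant subshift. If $H|_{Y\setminus U_u}$ is finite, then $H|_Y$ is finite.
\end{prop}

\begin{proof}
Passing to a finite index subgroup, we may assume that $H$ acts trivially on $Y\setminus U_u$. Let $\Sigma$ be a finite symmetric generating set of $H$. Let $\rho\ge n$ be a radius of all the elements of $\Sigma$ that is large enough for Lemma \ref{lem:wall} to apply to each of them.

By compactness there is $M$ with the following property: if $x\in Y$ and $u$ occurs in $x$ at no position of $[i-M,i+M]$, then $(hx)_i=x_i$ for all $h\in\Sigma$. Since $H$ does not move the occurrences of $u$, the same conclusion holds for all $h\in H$.

Put $R=2M+3\rho$ and let $x,y\in Y$ agree on $[-R,R]$. We choose $a\le-2\rho$ and $c\ge2\rho$, with $[a,c)\subseteq[-R,R]$, as follows.
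\begin{itemize}
\item If $u$ occurs in $x$ at some position of $[-R,-2\rho]$, let $a$ be such a position. Otherwise let $a=-R+M$. In this second case $H$ changes neither $x$ nor $y$ on $[a,a+\rho)$.
\item If $u$ occurs in $x$ at some position of $[2\rho-n,R-n]$, let $c-n$ be such a position. Otherwise let $c=R-n-M$. In this second case $H$ changes neither $x$ nor $y$ on $[c-\rho,c)$.
\end{itemize}
We claim that $hx$ and $hy$ agree on $[a,c)$ for every $h\in H$. Suppose that this is true for $h$, and let $\phi\in\Sigma$. Then $\phi hx$ and $\phi hy$ agree on $[a+\rho,c-\rho)$. They agree on $[a,a+\rho)$ as well: by Lemma \ref{lem:wall} if $u$ occurs at $a$, and because these coordinates never change otherwise. The same argument applies to $[c-\rho,c)$. This proves the claim by induction on the length of $h$.

In particular $(hx)_0=(hy)_0$. So every element of $H|_Y$ has radius $R$, and $H|_Y$ is finite.
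\end{proof}

\subsection{An isoperimetric inequality}

Assume now that $\sigma\in S$. We call $w\in\cL_n(X)$ \emph{exceptional} if it satisfies neither of the following conditions:
\begin{enumerate}[(a)]
\item $[w]$ consists of a single periodic point;
\item the subgroup $\langle\sigma\rangle H_w$ has index at most $b_n$ in $G$.
\end{enumerate}

\begin{lem}\label{lem:iso}
There are at most $b_n^2$ exceptional words of length $n$.
\end{lem}

\begin{proof}
Let $C\subseteq G/H_w$ be the component of an exceptional word $w$. It suffices to prove that $\sharp C\le b(C)^2$, and then to sum over such components.

There is no nontrivial closed path in $C$ with all its edges labelled $\sigma$. Indeed, if $v$ lay on such a path, then for $x\in[v]$ all the words $(\sigma^ix)_{[0,n)}$, $i\in\Z$, would be prescribed, and would repeat periodically. So $[v]$ would be a single periodic point. The same would be true of $[w]$, which is an image of $[v]$ under an automorphism.

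Call \emph{lines} the orbits of $\langle\sigma\rangle$ in $G/H_w$. As $\sigma$ is central, $G$ permutes the lines transitively, and their number is the index of $\langle\sigma\rangle H_w$. If we start from a vertex of $C$ and follow the edges labelled $\sigma$, we end at a singular vertex in the same line. Hence at most $b(C)$ lines meet $C$. Since (b) fails, some line does not meet $C$.

Let $\Lambda$ be a line that meets $C$. Take a shortest sequence $\phi_1,\dots,\phi_k\in S$ such that $\phi_k\cdots\phi_1\Lambda$ does not meet $C$. The lines $\Lambda_j=\phi_j\cdots\phi_1\Lambda$, $0\le j\le k$, are then pairwise distinct. Starting from $v\in\Lambda\cap C$, follow the edges labelled $\phi_1,\phi_2,\dots$ as long as they exist. We must stop before reaching $\Lambda_k$, so we stop at a singular vertex $\phi_j\cdots\phi_1v\in C\cap\Lambda_j$. This vertex determines $j$, through its line, and therefore it determines $v$. Thus $\sharp(\Lambda\cap C)\le b(C)$, and $\sharp C\le b(C)^2$.
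\end{proof}

\begin{cor}\label{cor:index}
Suppose that $X$ satisfies \eqref{eq:hyp} and has no isolated periodic point, and that $\sigma\in S$. Then $\langle\sigma\rangle H_u$ has finite index in $G$ for some $n\ge r$ and some $u\in\cL_n(X)$.
\end{cor}

\begin{proof}
By Lemmas \ref{lem:complexity}(4) and \ref{lem:singular}, there is $n\ge r$ with $p_X(n)>b_n^2$. Some word of length $n$ is then not exceptional, and it cannot satisfy (a).
\end{proof}

\subsection{Automorphisms that preserve a cylinder}

To apply Proposition \ref{prop:finite} we have to control $H_u$ far from the occurrences of $u$. This requires a second use of the complexity hypothesis, at a larger scale.

\begin{prop}\label{prop:order}
Suppose that $X$ satisfies \eqref{eq:hyp}. Let $u$ be a word of $X$ and let $h\in\Aut(X,\sigma)$ satisfy $h[u]=[u]$. Then the restriction of $h$ to $\partial U_u$ has finite order.
\end{prop}

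\begin{proof}
Suppose first that $\sigma^ih^j=\id$ for some $(i,j)\ne(0,0)$. If $i=0$, then $h$ has finite order. If $i\ne0$, then $\sigma^i[u]=[u]$, so $U_u$ is closed and $\partial U_u$ is empty. We may therefore assume that $\sigma$ and $h$ form a basis of a group isomorphic to $\Z^2$.

We use the graphs $\Gamma_m$ associated to $S=\{\sigma^{\pm1},h^{\pm1}\}$, with a common radius $r$ at least equal to the length of $u$. By \eqref{eq:hyp} and Lemma \ref{lem:singular}, we can fix $m\ge6r$ such that
$$b_m<q,\qquad\text{where } q=\lfloor m/(6r)\rfloor .$$
By Lemma \ref{lem:iso}, there are fewer than $q^2$ exceptional words of length $m$.
\smallskip

\noindent{\it Step 1: there is $D\ge m$ with the following property. Suppose that $x\in U_u$ has $D$ consecutive positions at which $u$ does not occur. Then every word $w$ of length $m$ that occurs in some $h^kx$ either is exceptional or satisfies $h^j[w]=[w]$ for some $1\le j\le q$.}

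Let $w$ be a word for which both alternatives fail. We show that there is $D_w\ge1$ such that, in every $y\in[w]$, the set of occurrences of $u$ is invariant under translation by $D_w$. It then suffices to take $D$ larger than $m$ and than all the $D_w$.

If $w$ satisfies (a), this is clear. If it satisfies (b), then $H_w$ contains an element $\sigma^ih^j$ with $1\le j\le q$, and $i\ne0$ by the choice of $w$. Take a closed path at $w$ with this label, of length $\ell$ say, and repeat it in both directions. We obtain vertices $w_z$ and integers $i_z,j_z$, for $z\in\Z$, such that
$$\sigma^{i_z}h^{j_z}[w]=[w_z],\qquad |i_{z+1}-i_z|\le1,\qquad i_{z+\ell}=i_z+i,\qquad w_{z+\ell}=w_z .$$
Since $h$ does not move the occurrences of $u$, the word $u$ occurs at $i_z$ in $y\in[w]$ if and only if it is a prefix of $w_z$. The sequence $(i_z)$ takes every integer value. So $D_w=|i|$ works.
\smallskip

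From now on we fix a point $x$ as in Step 1. Every point of $\partial U_u$ is a limit of such points, so it is enough to prove that $h^{q!}x=x$. For a finite interval $I$, consider the twosided sequence
$$x^I=\big((h^kx)_I\big)_{k\in\Z}.$$
We refer to $k$ as the time. We say that $I$ is \emph{good} if $x^I$ has a period at most $q$. Our aim is to cover $\Z$ by good intervals. By a \emph{block} of $x^I$ we mean its restriction to a time interval $[k,k+2q]$.
\smallskip

\noindent{\it Step 2: a bound on the number of words.} Let $I=[a,a+q)$ and $t=2rq$. For $0\le j<q$ and $k\in\Z$, let
$$w(j,k)=(h^kx)_{[a-j-t,\;a-j-t+m)}\in\cL_m(X).$$
Since $m\ge2q+2t$, this word determines, by a rule independent of $j$ and $k$, the rectangular array
$$R(j,k)=\big((h^{k+k'}x)_{a-j+i'}\big)_{0\le i'<2q,\ 0\le k'\le2q}.$$
The columns $j\le i'<j+q$ of this array form the block of $x^I$ that starts at time $k$.

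Suppose that some $w(j,k)$ is not exceptional. By Step 1 there is $1\le j'\le q$ with $w(j,k+lj')=w(j,k)$ for all $l\in\Z$. The blocks of $x^I$ starting at the times $k+lj'$ are then all equal, so $x^I$ has period $j'$. We conclude that
\begin{equation}\label{eq:few}
\text{if $I$ is not good, there are fewer than $q^2$ different words $w(j,k)$.}
\end{equation}

\noindent{\it Step 3: some interval of length $q$ is good.} There is an occurrence of $u$ in $x$ that is followed or preceded by $m$ positions with no occurrence. The two cases are symmetric. So, after shifting $x$, we assume that $u$ occurs at $0$ and at no position of $[1,m]$.

Take $a=t$ in Step 2. The last occurrence of $u$ in $w(j,k)=(h^kx)_{[-j,m-j)}$ is preceded by exactly $j$ letters. Hence this word determines $j$, and then also the block of $x^I$ starting at time $k$. If $I$ were not good, $x^I$ would have at least $q+1$ different blocks, by the Morse--Hedlund theorem. This would give at least $q(q+1)$ different words $w(j,k)$, contrary to \eqref{eq:few}.
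\smallskip

\noindent{\it Step 4: if $[a-q,a)$ is good, then $[a-q+1,a+1)$ or $[a,a+q)$ is good.} Let $e\le q$ be a period of $x^{[a-q,a)}$. Call a time $k$ a \emph{break} if $(h^{k+e}x)_a\ne(h^kx)_a$. If there is no break, then $[a-q+1,a+1)$ is good. Suppose then that there is a break and that $I=[a,a+q)$ is not good.

Say that the block of $x^I$ starting at time $k$ is \emph{broken} if $[k,k+2q-e]$ contains a break. The block itself shows which of these times are breaks. We claim that there are at least $q+1$ different broken blocks. If all blocks are broken, this is the Morse--Hedlund theorem. Otherwise, some break $k_0$ is immediately preceded or immediately followed by $2q-e+1$ times that are not breaks. The blocks starting at the times $k_0-d$, for $0\le d\le2q-e$, are broken. They are pairwise different, because $d$ is the position of their first break in the one case and of their last break in the other. As $2q-e+1\ge q+1$, the claim follows.

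Now let $k$ be the starting time of a broken block and let $0\le j<q$. The columns $0,\dots,j-1$ of $R(j,k)$ have period $e$, and column $j$ does not. So among such pairs $(j,k)$, the word $w(j,k)$ determines $j$ and the broken block. This gives at least $q(q+1)$ different words, again contrary to \eqref{eq:few}.
\smallskip

Starting from Step 3, and applying Step 4 and its mirror image repeatedly, we cover $\Z$ by good intervals. Therefore $h^{q!}x=x$.
\end{proof}

\subsection{Proof of Theorem \ref{theo:main}}

Statement (3) will follow from Statement (2) and the next lemma, which is an equivariant form of the Morse--Hedlund argument.

\begin{lem}\label{lem:bound}
Let $(X,\sigma)$ be an infinite transitive subshift. If a group $G\le\Aut(X,\sigma)$ contains $\langle\sigma\rangle$ with finite index $k$, then $\liminf p_X(n)/n\ge k$.
\end{lem}

\begin{proof}
Since $\langle\sigma\rangle$ is central and infinite cyclic, the transfer $g\mapsto g^k$ is a homomorphism from $G$ to $\langle\sigma\rangle$. After rescaling, it gives a surjective homomorphism $\nu\colon G\to\Z$ with $e=\nu(\sigma)\ge1$. Its kernel $F$ is finite, and $k=e\cdot\sharp F$. Choose $\theta\in G$ with $\nu(\theta)=1$.

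Let $G_N=\nu^{-1}[0,N)$. The \emph{$N$-pattern} of $x\in X$ is the map $P_N(x)\colon G_N\to\cA$, $g\mapsto(gx)_0$. The group $F$ acts on $N$-patterns by $(fP)(g)=P(gf)$, so that $fP_N(x)=P_N(fx)$. Call a pattern \emph{free} if its stabilizer is trivial. The number $c(N)$ of free $N$-patterns is a multiple of $\sharp F$. A point with dense orbit is fixed by no nontrivial automorphism. So a suitable shift of such a point has a free $N_0$-pattern, for some $N_0$.

The maps $\alpha\colon P_{N+1}(x)\mapsto P_N(x)$ and $\beta\colon P_{N+1}(x)\mapsto P_N(\theta x)$ are well defined and surjective. They satisfy $\alpha(fP)=f\alpha(P)$ and $\beta(fP)=\theta f\theta^{-1}\beta(P)$. Hence, under either map, the preimages of a free pattern are free. In particular $c(N+1)\ge c(N)$.

Suppose that $c(N+1)=c(N)$ for some $N\ge N_0$. Then $\alpha$ and $\beta$ restrict to bijections from the free $(N+1)$-patterns to the free $N$-patterns. So if $P_N(x)$ is free, then all the $P_N(\theta^ix)$, $i\in\Z$, are free and are determined by $P_N(x)$. These patterns give $(gx)_0$ for every $g\in G$, so they determine $x$. Thus the set of points with a free $N$-pattern is finite. It is also nonempty, open, and invariant under $\theta$ and $F$, hence under $\sigma$. This is impossible, as $X$ has no isolated periodic point.

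Therefore $c(N)\ge(N-N_0)\cdot\sharp F$ for $N\ge N_0$. Let $r$ be a common radius of the elements of the finite set $G_e$. Since $G_{en}=\bigcup_{0\le i<n}\sigma^iG_e$, the word $x_{[-r,n+r)}$ determines $P_{en}(x)$. So $p_X(n+2r)\ge c(en)\ge kn-N_0\cdot\sharp F$ for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
(1) Let $\cC$ be the class of virtually abelian groups, and suppose that some finitely generated $G\le\Aut(X,\sigma)$ is not in $\cC$. We may add $\sigma$ to its generators. By Lemma \ref{lem:zorn}, and since \eqref{eq:hyp} passes to subshifts, we may assume that $G$ is $\cC$-critical.

Then $X$ has no isolated periodic point. Indeed, the $G$-orbit $O$ of such a point would be finite and open, and $G$ would embed in $G|_O\times G|_{X\setminus O}\in\cC$.

Choose a finite symmetric generating set $S$ of $G$ containing $\sigma$. By Corollary \ref{cor:index}, there is a word $u$ such that $G'=\langle\sigma\rangle H_u$ has finite index in $G$. This subgroup preserves $U=U_u$. By Lemma \ref{lem:critical}, the finitely generated group $H_u|_{\partial U}$ is virtually abelian. By Proposition \ref{prop:order}, its elements have finite order. So it is finite. Proposition \ref{prop:finite}, applied to $Y=\overline U$, shows that $H_u|_{\overline U}$ is finite. Hence $G'|_{\overline U}$ is virtually cyclic, which contradicts Lemma \ref{lem:critical}.

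The last assertion of (1) holds because a group is amenable as soon as its finitely generated subgroups are.
\smallskip

(2) If $X$ is finite, then $\Aut(X,\sigma)=\langle\sigma\rangle$. So assume that $X$ is infinite, and let $G$ be a finitely generated subgroup containing $\sigma$. Corollary \ref{cor:index} again gives a word $u$ such that $\langle\sigma\rangle H_u$ has finite index in $G$. The group $H_u$ is virtually abelian by (1), so $H_u|_{\partial U_u}$ is finite by Proposition \ref{prop:order}. By transitivity $\overline{U_u}=X$, and Proposition \ref{prop:finite} shows that $H_u$ is finite. Thus $G/\langle\sigma\rangle$ is finite.
\smallskip

(3) We may assume that $\lambda=\liminf p_X(n)/n$ is finite. By (2) and Lemma \ref{lem:bound}, every finitely generated subgroup of $\Aut(X,\sigma)/\langle\sigma\rangle$ has at most $\lambda$ elements. So the whole group has at most $\lambda$ elements.
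\end{proof}

\section{Examples illustrating Theorem \ref{theo:main}}\label{sec:examples}

The following examples, which are known or elementary, show that each statement of the theorem is sharp.

\subsection{Two subshifts of complexity $(n+1)^2$}

Let $W\subseteq\{0,1\}^\Z$ be the set of sequences with at most one symbol $1$, and let $X_1=W\times W$. Its complexity is $(n+1)^2$. An example of this complexity whose automorphism group contains a free semigroup is due to V. Salo and M. Schraudner (see \cite{CKslow}). Here is a direct check that Statement (1) fails for $X_1$.

For $d\in\Z$, let $O_d$ be the orbit formed by the pairs whose two symbols $1$ are at positions $i$ and $i+d$ respectively, for some $i$. The automorphism $\id\times\sigma^{-1}$ sends $O_d$ to $O_{d+1}$. Consider also the involution that exchanges the coordinates $i$ and $i+1$ of the second sequence when the first has a $1$ at $i$. It exchanges $O_0$ and $O_1$, and preserves the other $O_d$. The group generated by these two automorphisms induces every finitely supported permutation of the orbits $O_d$. So it is not virtually abelian.

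Next, let $X_2$ be the product of two Sturmian subshifts with angles $\alpha_1,\alpha_2$ such that $1,\alpha_1,\alpha_2$ are rationally independent. It is minimal, its complexity is $(n+1)^2$, and its automorphism group is $\Z^2$ \cite[Section 6.1]{DDMP}. So the quotient by the shift has an element of infinite order, and Statement (2) fails.

\subsection{No positive constant suffices}

Given a subshift $X$ and $k\ge2$, insert $k-1$ copies of a new letter after each letter of each point of $X$. Let $X^{(k)}$ be the set of all shifts of the resulting sequences. It is minimal when $X$ is. The group $\Aut(X,\sigma)$ embeds in $\Aut(X^{(k)},\sigma)$, by acting on the old letters and leaving the new ones in place. Moreover $p_{X^{(k)}}(n)\le k\,p_X(\lceil n/k\rceil)$. Hence $X_1^{(k)}$ and $X_2^{(k)}$ violate Statements (1) and (2) respectively, while both satisfy $\limsup p(n)/n^2\le1/k$.

\subsection{Equality in Statement (3)}

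Let $(X,\sigma)$ be a Sturmian subshift and let $k\ge1$. The system $(X,\sigma^k)$ is minimal, and it is conjugate to a subshift over the alphabet $\cL_k(X)$ with complexity $kn+1$. The automorphism $\sigma$ has order $k$ modulo $\langle\sigma^k\rangle$. So the bound in Statement (3) is attained for every $k$.

\section{The group of automorphisms of zero entropy subshifts}\label{sec:entropy}

We now apply the graphs of Section \ref{sec:graph} with no polynomial bound on the complexity. The first result proves the conjecture of Cyr and Kra \cite{CKstr}; see also \cite{FT}.

\begin{theo}\label{theo:amenable}
The automorphism group of a minimal subshift of zero entropy is amenable. More generally, $\Aut(X,\sigma)$ is amenable whenever $X$ has zero entropy and contains no infinite strictly decreasing sequence of subshifts.
\end{theo}

The second result needs no assumption on the subshifts of $X$. Recall that a countable group $G$ with \emph{property (T)} is finitely generated, and that its quotients have property (T). Moreover, for each finite generating set $S$ there is $\delta>0$ with the following property: a unitary representation of $G$ has a nonzero invariant vector as soon as it has a unit vector $\xi$ with $\|\phi\xi-\xi\|<\delta$ for all $\phi\in S$. We refer to \cite{BHV} for these facts.

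\begin{theo}\label{theo:T}
If $(X,\sigma)$ has zero entropy, then every subgroup of $\Aut(X,\sigma)$ with property {\rm(T)} is finite.
\end{theo}

Groups with exponentially distorted elements, such as ${\rm SL}_3(\Z)$, were already excluded in \cite{CFKP}. The entropy assumption in Theorem \ref{theo:T} is needed. The infinite group ${\rm SL}_3(\F_2[t])$ has property (T) \cite{BHV}, and it acts faithfully on the full shift $(\F_2^3)^\Z$ by linear cellular automata, with $t$ acting as the shift.

Both theorems rely on the following lemma, in which $S$, $G$ and $H_u$ are as in Section \ref{sec:graph}.

\begin{lem}\label{lem:folner}
Suppose that $X$ has zero entropy. For every $\e>0$ there are a word $u$ and a nonempty finite set $C\subseteq G/H_u$ such that $\sharp(\phi C\setminus C)\le\e\cdot\sharp C$ for all $\phi\in S$.
\end{lem}

\begin{proof}
By Lemmas \ref{lem:complexity}(3) and \ref{lem:singular}, there is $n\ge r$ with $b_n\le\e\,p_X(n)$. Some component $C$ of $\Gamma_n$ then satisfies $b(C)\le\e\cdot\sharp C$. Take any $u\in C$ and apply \eqref{eq:boundary}.
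\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:amenable}]
It is enough to show that the group $G$ generated by a finite symmetric set $S\subseteq\Aut(X,\sigma)$ satisfies F{\o}lner's condition. Let $\e>0$, and take $u$ and $C$ from Lemma \ref{lem:folner}.

Suppose first that $X$ is minimal. Then $X\setminus U_u$ is empty, so $H_u$ is finite by Proposition \ref{prop:finite}. The union $\Phi\subseteq G$ of the cosets in $C$ is therefore a finite set, and $\sharp(\phi\Phi\setminus\Phi)\le\e\cdot\sharp\Phi$ for all $\phi\in S$. This proves the first assertion.

For the general case we argue by contradiction. Replacing $X$ by a subshift that is minimal among those with a nonamenable automorphism group, we may assume that all proper subshifts of $X$ have amenable automorphism groups. Then $H_u|_{X\setminus U_u}$ is amenable. The kernel of this restriction is locally finite by Proposition \ref{prop:finite}, so $H_u$ is amenable.

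Let $T\subseteq G$ be a set of representatives of the cosets in $C$. Whenever $\phi\in S$ and $g\in T$ satisfy $\phi gH_u\in C$, write $\phi g=g'h_{\phi,g}$ with $g'\in T$ and $h_{\phi,g}\in H_u$. Choose a nonempty finite set $E\subseteq H_u$ such that $\sharp(h_{\phi,g}E\setminus E)\le\e\cdot\sharp E$ for all these pairs. The set $\Phi=TE$ has $\sharp C\cdot\sharp E$ elements, and $\sharp(\phi\Phi\setminus\Phi)\le2\e\cdot\sharp\Phi$ for all $\phi\in S$. So $\Aut(X,\sigma)$ is amenable, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:T}]
Suppose that $G\le\Aut(X,\sigma)$ is infinite and has property (T), and let $\cC$ be the class of finite groups. Zero entropy passes to subshifts and property (T) passes to quotients. So, by Lemma \ref{lem:zorn}, we may assume that $G$ is $\cC$-critical.

Let $S$ be a finite symmetric generating set of $G$ and let $\delta$ be as above. Apply Lemma \ref{lem:folner} with $\e<\delta^2/2$. The normalized indicator function $\xi\in\ell^2(G/H_u)$ of $C$ satisfies $\|\phi\xi-\xi\|^2\le2\e<\delta^2$ for all $\phi\in S$. Hence $\ell^2(G/H_u)$ has a nonzero invariant vector, which means that $H_u$ has finite index in $G$. By Lemma \ref{lem:critical}, the group $H_u$ has a finite image on $\partial U_u$ and an infinite image on $\overline{U_u}$. This contradicts Proposition \ref{prop:finite}.
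\end{proof}

\section{Final comments and open questions}

\subsection{Amenability}

Theorem \ref{theo:amenable} has two hypotheses, and we do not know whether either one can be dropped. With positive entropy, the singular vertices may form a fixed proportion of $\Gamma_n$, and the proof of Lemma \ref{lem:folner} breaks down.

\begin{question}
Is there a minimal subshift, necessarily of positive entropy, whose automorphism group is not amenable?
\end{question}

Without a condition on the subshifts of $X$, Lemma \ref{lem:folner} still holds, but we cannot show that $H_u$ is amenable. So we leave open the following question of Cyr and Kra \cite{CKslow}. Theorem \ref{theo:main} answers it positively for subquadratic complexity, and Theorem \ref{theo:T} shows that a counterexample cannot come from property (T).

\begin{question}
Does every subshift of zero entropy have an amenable automorphism group?
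\end{question}

\subsection{Polynomial complexity}

It is asked in \cite[Section 6.2]{DDMP} whether a minimal or transitive subshift with $0<\liminf p_X(n)/n^d<\infty$ has an automorphism group that is virtually $\Z^k$ for some $k\le d$. Theorem \ref{theo:main}(3) gives a positive answer for $d=1$. Statement (2) suggests that in higher degree one should consider finitely generated subgroups and allow a locally finite kernel.

\begin{question}
Let $(X,\sigma)$ be a minimal subshift with $\liminf p_X(n)/n^{d+1}=0$, and let $G\le\Aut(X,\sigma)$ be finitely generated. Does $G$ have a locally finite normal subgroup $N$ such that $G/N$ has polynomial growth of degree at most $d$?
\end{question}

The answer is yes for $d=1$ by Theorem \ref{theo:main}(2). By \cite{CKstr}, it is also yes for torsion-free $G$ when $p_X(n)=o(n^{d+1})$.

\end{document}
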